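\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\limit}[1]{\lim\nolimits_{#1}}
\def\af{\mathfrak{a}}
\def\df{\mathfrak{d}}
\def\gf{\mathfrak{g}}
\def\hf{\mathfrak{h}}
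\def\jf{\mathfrak{j}}
\def\lf{\mathfrak{l}}
\def\mf{\mathfrak{m}}
\def\nf{\mathfrak{n}}
\def\pf{\mathfrak{p}}
\def\qf{\mathfrak{q}}
\def\uf{\mathfrak{u}}
\def\vf{\mathfrak{v}}
\def\la{\langle}
\def\ra{\rangle}

\title[Real spherical spaces]{The isomorphism theorem for real spherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M27, 14M17, 14L30, 22F30}
\keywords{spherical varieties, boundary degenerations, uniqueness}

\begin{document}

\begin{abstract}
Let $Z=G/H$ be a real spherical space. Each spherical root $\sigma$ of $Z$
gives a boundary degeneration $Z_\sigma$, which has $\sigma$ as its only
spherical root and has the same slice as $Z$ in the local structure theorem.
We show that $Z$ is determined by these degenerations: an isomorphism between
the slices of two real spherical spaces extends to the spaces if and only if it
extends to every $Z_\sigma$. The proof is valid over any field of
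characteristic zero and uses no classification. Over $\C$ it reduces Losev's
uniqueness theorem to the case of a single spherical root.
\end{abstract}

\maketitle

\section{Introduction}

A homogeneous space of a complex reductive group is called {\it spherical} if a
Borel subgroup has an open orbit in it. Luna \cite{Lu} attached combinatorial
invariants to such a space, and the uniqueness theorem of Losev \cite{Lo} says
that they determine it up to isomorphism. This is one half of the classification
of spherical spaces. For the other half, existence, see \cite{BP}, \cite{CF}.

Now let $G$ be a real reductive algebraic group with minimal parabolic subgroup
$P=MAN$, and let $Z=G/H$ be {\it real spherical}, so that $P$ has an open orbit.
By the local structure theorem of Knop, Kr\"otz and Schlichtkrull \cite{KKS},
there is a parabolic subgroup $Q=LU$ such that this orbit has the form
$U\times Z_\el$, with slice $Z_\el=L/L\cap H$. Knop and Kr\"otz \cite{KK} added
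a set $S$ of spherical roots. They regard these data as a generalization of the
Tits index of a reductive group, and they point out that the data do not
determine $Z$. What has been missing is a counterpart of the isomorphism theorem
of Tits \cite{Ti}, or of the theorem of Losev. If the complexification of $Z$ is
spherical, one can combine \cite{Lo} with Galois descent, see \cite{BG}. For $H$
reductive there are the lists of \cite{KKPS}, and for $G$ of real rank one there
is \cite{Ki}. But in general the complexification is not spherical, and real
spherical spaces occur in continuous families (Remark \ref{family}).

In this paper we prove an isomorphism theorem for all real spherical spaces. For
$\sigma\in S$ let $Z_\sigma=G/H_\sigma$ be the boundary degeneration of $Z$ whose
only spherical root is $\sigma$. It has the same slice as $Z$. Let $Z'$ be a
second real spherical space with the same $Q$ and $S$. We show in Theorem
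\ref{iso} that
\begin{quote}
{\it an $L$-isomorphism $Z_\el\to Z'_\el$ extends to a $G$-isomorphism $Z\to Z'$
if and only if it extends to a $G$-isomorphism $Z_\sigma\to Z'_\sigma$ for every
$\sigma\in S$.}
\end{quote}
Thus all invariants of a real spherical space beyond its slice, continuous as well
as discrete, are already visible in spaces with one spherical root. The same holds
over any field of characteristic zero, and we work in that generality. Over $\C$
we obtain a new proof of Losev's theorem from the classical case of one spherical
root. We do not settle the question of existence, that is, which families
$(Z_\sigma)_{\sigma\in S}$ occur.

The proof compares two spherical subalgebras as deformations of their common
horospherical degeneration, a point of view which in the complex case goes back
to \cite{AB}, \cite{CF}, \cite{ACF}. Their first difference is a cocycle for one
of the algebras $\hf_\sigma$, and by a convexity argument we can arrange that its
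leading weight makes an acute angle with $\sigma$. The main step is to show that
such a cocycle is trivial in leading order. For that we evaluate it on a singular
covector and move the covector along a torus orbit. This device is modelled on
the flats of Knop \cite{Kn} and the limit subalgebras of Kuit and Sayag
\cite{KuS}.

\section{Spherical subalgebras}

We fix a field $k$ of characteristic zero with algebraic closure $K$. The reader
may take $k=\R$. Groups, varieties and morphisms are algebraic and defined over
$k$ unless stated otherwise. Lie algebras are written with Gothic letters, and
extension of scalars to $K$ is suppressed from the notation.

Let $G$ be a connected reductive group and $P=MAN$ a minimal parabolic subgroup.
Here $A$ is a maximal split torus and $M$ is anisotropic. We equip $\gf$ with the
trace form $\la\cdot,\cdot\ra$ of a faithful representation. It is rational and
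positive definite on the $\Q$-span $\af_\Q$ of the cocharacters of $A$, and we use
it to regard characters of $A$ as elements of $\af_\Q$. Weights and roots always
refer to $A$, and the positive roots are those of $\nf$. Root spaces are denoted
$\gf^\alpha$, and $v_\gamma$ is the component of weight $\gamma$ of a vector $v$.
For a cocharacter $\lambda$ of $A$ we write
$$\limit\lambda x:=\lim_{s\to\infty}\lambda(s)x\,.$$

We call a subgroup $H$, its Lie algebra $\hf$, and the space $Z=G/H$
{\it spherical} if $\hf+\pf=\gf$. In other words, we always place the base point
$z_0$ in the open $P$-orbit.

The following standard fact will be used several times (cf.~\cite{KKS},
Lemma 2.6).

\begin{lemma}\label{exp}
Let $\vf\subseteq\nf$ be a subalgebra which is a sum of root spaces, and let
$\xi\in\af_\Q$ be positive on all roots of $\vf$, or negative on all of them.
Then $v\mapsto\Ad(v)\xi$ is an isomorphism from $\exp\vf$ onto $\xi+\vf$.
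\end{lemma}

\subsection{Normalized base points}

Let $H$ be spherical. The local structure theorem (\cite{KKS}, Thms.~2.3 and 2.8
for $k=\R$, and \cite{KK} in general) provides a unique parabolic subgroup
$Q=LU\supseteq P$, with $L\supseteq MA$, such that
\begin{equation}\label{LST}
\lf_{\mathrm n}\subseteq\qf\cap\hf\subseteq\lf
\end{equation}
after conjugating $H$ by a suitable element of $U(k)$. Here $\lf_{\mathrm n}$ is
the sum of the isotropic simple ideals of $\lf$, and $QH=PH$.

Assume (\ref{LST}). Put $\lf_H=\lf\cap\hf$ and $\af_H=\af\cap\hf$. Then $\lf_H$
is the Lie algebra of a reductive group, and
$\lf_H=\lf_{\mathrm n}+(\mf\cap\hf)+\af_H$. Let $\df$ be the orthogonal complement
of $\lf_H$ in $\lf$ and put $\af_Z=\af\cap\df$. Then $A$ centralizes $\df$, the
space $\af_Z$ is central in $\lf$, and $\af=\af_H\oplus\af_Z$ orthogonally. With
$\bar Q=L\bar U$ opposite to $Q$ we have
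\begin{equation}\label{graph}
\hf=\lf_H\oplus\Gr(T),\qquad \Gr(T)=\{X+TX\mid X\in\bar\uf\},
\end{equation}
for a unique linear map $T:\bar\uf\to\df\oplus\uf$. This description goes back to
Brion \cite{Br}. We extend such maps by zero on $\qf$. The weights of $T$ lie in
$\af_Z$, and each has the form $\alpha+\beta$, where $\alpha$ is a root of $\uf$
and $\beta$ is a root of $\uf$ or zero. The map $T=0$ corresponds to the
horospherical subalgebra
$$\hf_\emptyset=\lf_H\oplus\bar\uf\,.$$

Condition (\ref{LST}) does not fix the base point within its $U$-orbit, and we now
remove this freedom. Let $2\rho\in\af_\Q$ be the sum of the roots of $\uf$, counted
with multiplicity. It is central in $\lf$ and positive on the roots of $\uf$.

\begin{definition}
A subalgebra $\hf$ is {\it normalized} (with respect to $Q$) if
$$-\tr(\ad X|_\hf)=\la2\rho,X\ra\qquad(X\in\hf).$$
\end{definition}

This is a closed condition, it is invariant under $L$, and $\hf_\emptyset$
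satisfies it.

\begin{lemma}\label{norm}
Let $H$ be spherical. There is a unique $u\in U(K)$ such that $\Ad(u)\hf$ is
normalized, and $u$ is $k$-rational. If $\hf$ is normalized, then
$Q\cap H\subseteq L$ and $H=H^0(L\cap H)$.
\end{lemma}

\begin{proof}
The linear forms $-\tr(\ad(\cdot)|_\hf)$ and $\la2\rho,\cdot\ra$ agree on
$\qf\cap\hf$. It suffices to check this in the position (\ref{LST}), where it
follows from $\hf/\lf_H\simeq\bar\uf$. Hence there is a unique $\zeta(\hf)\in\gf$
which represents the first form on $\hf$ and the second on $\qf$. We have
$\zeta(\hf)\in2\rho+\uf$ and $\zeta(\Ad(q)\hf)=\Ad(q)\zeta(\hf)$ for $q\in Q$, and
$\hf$ is normalized if and only if $\zeta(\hf)=2\rho$. The first assertion now
follows from Lemma \ref{exp}. If $\hf$ is normalized, then $Q\cap H$ fixes $2\rho$
and so lies in $L$. Finally, $PH^0$ is the only open $P\times H^0$-double coset.
It therefore contains $H$, and thus $H=H^0(P\cap H)=H^0(L\cap H)$.
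\end{proof}

From now on base points are normalized. The {\it slice}
$$Z_\el:=L\cdot z_0\simeq L/L\cap H$$
is then intrinsic. It consists of the points of the open $P$-orbit whose isotropy
algebra is normalized.

\subsection{Spherical roots and boundary degenerations}

We collect what we need from the theory of Knop and Kr\"otz.

\begin{prop}\label{facts}
Let $H$ be spherical, with $\hf$ normalized and written as in {\rm(\ref{graph})}.
\begin{enumerate}
\item The weights of $T$ span a simplicial cone. Let $S$, the set of {\rm spherical
roots}, consist of the primitive vectors of the root lattice on its extremal rays.
The orthogonal reflections $s_\sigma$, $\sigma\in S$, generate a finite group $W_Z$.
A fundamental domain for $W_Z$ in the real span of $\af_Z\cap\af_\Q$ is
$$\af_Z^-=\{Y\mid\la\sigma,Y\ra\le0\ \text{ for all }\sigma\in S\}.$$
\item For $\sigma\in S$ let $T^\sigma$ be the sum of the components of $T$ whose
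weights are multiples of $\sigma$. Then $\hf_\sigma:=\lf_H\oplus\Gr(T^\sigma)$ is
the Lie algebra of a spherical subgroup $H_\sigma$ with $L\cap H_\sigma=L\cap H$.
The {\rm boundary degeneration} $Z_\sigma=G/H_\sigma$ has the single spherical
root $\sigma$.
\item Suppose that $S=\{\sigma\}$ and that $H$ is connected. Let $A^\sigma$ be the
identity component of the kernel of $\sigma$ in $A$. It normalizes $H$, and
$\hat Z=G/HA^\sigma$ has an equivariant open embedding into a variety
$\hat Z\cup D$ with the following properties.
\begin{enumerate}
\item[(a)] For every $x\in\hat Z(k)$ and every cocharacter $\lambda$ of $A$, the
limit $\limit\lambda x$ exists in $\hat Z\cup D$.
\item[(b)] The map $gHA^\sigma\mapsto\Ad(g)\hf$ extends to a morphism from
$\hat Z\cup D$ to the Grassmannian of $\gf$, which takes the points of $D$ to
$G(K)$-conjugates of $\hf_\emptyset$.
\end{enumerate}
\end{enumerate}
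\end{prop}

\begin{proof}
See \cite{KK}, in particular Cors.~10.9 and 12.5, and for $k=\R$ also \cite{KKSS},
\cite{DKKS}. The variety in (3) is the standard embedding of $\hat Z$, and (a)
expresses that it completes the set of rational points.

These references use a base point supplied by the proof of the local structure
theorem. Let $\hf_1$ be its isotropy algebra. We check that $\hf_1$ can be replaced
by the normalized algebra $\Ad(u)\hf_1$. For $\lambda$ in the interior of $\af_Z^-$
we have $\limit\lambda\hf_1=\hf_\emptyset$, and hence
$\limit\lambda\zeta(\hf_1)=2\rho$. As $\zeta(\hf_1)$ commutes with $\af_H$, it
follows that the weights of $\zeta(\hf_1)-2\rho$ lie in the cone spanned by $S$. By
Lemma \ref{exp} so do the weights of $\log u$. Thus $\lambda(s)u\lambda(s)^{-1}$
converges for all $\lambda\in\af_Z^-$, and the limit is $1$ for interior $\lambda$.
This shows that the weights of $T$ remain in the cone, and that the degenerations
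change only by conjugation with elements of $U$. No extremal ray is lost, since
$Z_\sigma$ is not horospherical.
\end{proof}

Being a limit of conjugates of $\hf$ under $A$, each $\hf_\sigma$ is normalized. So
$Z$ and all the $Z_\sigma$ have the same slice.

\subsection{A regular element}\label{regular}

In the proof of the main theorem we shall assume:
\begin{equation}\label{star}
\text{there is $\xi_0\in\af_Z\cap\af_\Q$, orthogonal to $\hf$ and positive on all
roots of $\uf$.}
\end{equation}
This can always be arranged. Replace $G$ by $G\times\Gm$, with the standard form on
the second factor, and replace $\hf$ by
$$\tilde\hf=\{(X,\la2\rho,X\ra)\mid X\in\hf\}.$$
Since $\hf$ is normalized, this is the Lie algebra of the graph of a character of
$H$. It is spherical and normalized, and $\xi_0=(2\rho,-1)$ satisfies (\ref{star}).
The map $T$ is merely composed with an injective $A$-equivariant map, which depends
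only on $\lf_H$. In particular $S$ does not change. Note also that the same $\xi_0$
serves for all normalized subalgebras with a given $\lf_H$.

\section{Determination by the spherical roots}

\begin{theorem}[Isomorphism theorem, Lie algebra case]\label{main}
Let $\hf=\lf_H\oplus\Gr(T)$ be a normalized spherical subalgebra with set of
spherical roots $S$. Let $\hf'=\lf_H\oplus\Gr(T')$ be a normalized subalgebra of
$\gf\otimes K$ such that
\begin{enumerate}
\item all weights of $T'$ lie in the cone spanned by $S$,
\item $(T')^\sigma=T^\sigma$ for all $\sigma\in S$.
\end{enumerate}
Then $\hf'=\hf$. In particular, a normalized spherical subalgebra is determined by
$\hf_\emptyset$ and the $\hf_\sigma$.
\end{theorem}

Recall that a {\it cocycle} for a subalgebra $\hf$ is a linear map
$c:\hf\to\gf/\hf$ with
$$c([X,X'])=[X,c(X')]-[X',c(X)]\,.$$
We call $C\in\End(\gf\otimes K)$ a cocycle for $\hf$ if $X\mapsto CX+\hf$ is one.
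The proof of the theorem rests on the following result, which is established in
Section \ref{one root}.

\begin{prop}\label{acute}
Let $\hf$ be a normalized spherical subalgebra with $S=\{\sigma\}$ which satisfies
{\rm(\ref{star})}. Let $\gamma\in\af_Z$ be a root of $\uf$ which is not
proportional to $\sigma$, and assume
$$\la\gamma,\sigma\ra>0\,.$$
Let $C$ be a cocycle for $\hf$ with all weights in $\gamma+\Q_{\ge0}\,\sigma$. Then
$$\la\xi,C_\gamma X\ra=0\qquad(X\in\gf^{-\gamma},\ \xi\in\af_Z\cap\gamma^\perp).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{regular} we may assume that (\ref{star}) holds and that $\xi_0$ is
orthogonal to $\hf'$ as well. Let $\Gamma$ be the set of weights of $T'-T$, and
suppose that it is not empty. It lies in the cone spanned by $S$, and by (2) none
of its elements is proportional to a spherical root. We first choose a suitable
element of $\Gamma$.

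\begin{lemma}\label{convex}
There exist $\sigma\in S$, $\gamma\in\Gamma$ and a cocharacter $\lambda$ in the
relative interior of the wall $\af_Z^-\cap\sigma^\perp$ such that
$\la\gamma,\sigma\ra>0$ and every $\gamma'\in\Gamma$ satisfies
\begin{equation}\label{leading}
\la\gamma',\lambda\ra<\la\gamma,\lambda\ra\qquad\text{or}\qquad
\gamma'\in\gamma+\Q_{\ge0}\,\sigma\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi(Y)=\max_{\gamma\in\Gamma}\la\gamma,Y\ra$ for $Y\in\af_Z^-$, and extend
$\psi$ to a continuous $W_Z$-invariant function. It is piecewise linear, and convex
on each chamber.

Let $\lambda$ be a point in the relative interior of the wall of $\sigma$, generic
in the sense that two elements of $\Gamma$ agree on $\lambda$ only if they differ
by a multiple of $\sigma$. There is then a unique $\gamma\in\Gamma$ with
(\ref{leading}). Near $\lambda$ the function $\psi$ is given by $\gamma$ on the
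side $\sigma\le0$ and by $s_\sigma\gamma$ on the other side. Hence it is convex
near $\lambda$ if $\la\gamma,\sigma\ra\le0$.

Suppose that this inequality holds for all $\sigma$ and all generic rational
$\lambda$. Then $\psi$ is locally convex outside a finite union of subspaces of
codimension two, and so it is convex. It vanishes on the $W_Z$-fixed vectors, and
averaging over $W_Z$ gives $\psi\ge0$. But $\psi$ is negative in the interior of
$\af_Z^-$. This contradiction proves the lemma.
\end{proof}

Take $\sigma,\gamma,\lambda$ as in the lemma, and let $C$ be the sum of the
components of $T'-T$ with weights in $\gamma+\Q_{\ge0}\,\sigma$. Then
$C_\gamma\neq0$, and
\begin{equation}\label{secant}
\limit\lambda T=\limit\lambda T'=T^\sigma,\qquad
\lim_{s\to\infty}s^{-\la\gamma,\lambda\ra}\lambda(s)(T'-T)=C\,.
\end{equation}
The condition on $R\in\Hom(\bar\uf,\df\oplus\uf)$ that $\lf_H\oplus\Gr(R)$ be a
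subalgebra is an equation $F(R)=0$, where
$$F:\Hom(\bar\uf,\df\oplus\uf)\to\Hom(\textstyle\bigwedge^2\hf_\emptyset,\df\oplus\uf)$$
is polynomial and $A$-equivariant. At a solution $R$, the kernel of $dF_R$ consists
of cocycles for $\lf_H\oplus\Gr(R)$. Since $F$ vanishes at $\lambda(s)T$ and
$\lambda(s)T'$, it follows from (\ref{secant}) that $dF_{T^\sigma}(C)=0$. The
component of weight $\gamma$ of this equation is $dF_0(C_\gamma)=0$. Thus $C$ is a
cocycle for $\hf_\sigma$, and $C_\gamma$ is a cocycle for $\hf_\emptyset$.

We claim that
\begin{equation}\label{no a}
\la\af_Z,C_\gamma\bar\uf\ra=0\,.
\end{equation}
Only $\gf^{-\gamma}$ can contribute, so we may assume that $\gamma$ is a root of
$\uf$. Proposition \ref{acute}, applied to $\hf_\sigma$, shows that
$C_\gamma\gf^{-\gamma}$ is orthogonal to $\af_Z\cap\gamma^\perp$. It is also
orthogonal to $\xi_0$, because $\xi_0$ is orthogonal to $\hf$, $\hf'$ and
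$\bar\uf$. As $\la\gamma,\xi_0\ra>0$, this proves (\ref{no a}).

The next lemma, applied to $E=C_\gamma$, now shows that $\gamma$ is proportional to
a spherical root. This is a contradiction, and the theorem follows.
\end{proof}

\begin{lemma}\label{horo}
Assume {\rm(\ref{star})}. Let $E:\bar\uf\to\df\oplus\uf$ be a non-zero cocycle for
$\hf_\emptyset$, of a weight $\gamma$ in the cone spanned by $S$. If
$\la\af_Z,E\bar\uf\ra=0$, then $\gamma$ is proportional to a spherical root.
\end{lemma}

\begin{proof}
Denote by $\bar\alpha$ the orthogonal projection of a root $\alpha$ to $\af_Z$. It
is zero for the roots of $\lf$, and positive on $\xi_0$ for the roots of $\uf$. Let
$X\in\gf^{-\alpha}$ and $X'\in\gf^{-\beta}$ lie in $\bar\uf$. Every $\xi\in\af_Z$
is orthogonal to $\hf_\emptyset$, so we may pair the cocycle identity with $\xi$.
The left side vanishes by assumption, and we obtain
\begin{equation}\label{sym}
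\la\alpha,\xi\ra\,\la EX',X\ra=\la\beta,\xi\ra\,\la EX,X'\ra\qquad(\xi\in\af_Z).
\end{equation}
Suppose that $\la EX,X'\ra\ne0$. Then $\alpha+\beta=\gamma$, and (\ref{sym}) shows
that $EX'\neq0$ and that $\bar\alpha$ and $\bar\beta$ are proportional. Hence both
are multiples of $\gamma$.

Let $\vf\subseteq\bar\uf$ be the sum of the root spaces $\gf^{-\alpha}$ with
$\bar\alpha\notin\Q\gamma$. By what we have just seen, $E\vf$ has no component in
$\uf$. It has no component in $\df$ either, since only $\gf^{-\gamma}$ is mapped
into $\df$. So $E$ vanishes on $\vf$, and by the cocycle identity it vanishes on
$$\jf:=\vf+[\vf,\vf]\,.$$
The remaining root spaces of $\bar\nf$ normalize $\vf$, and hence $\jf$ is an ideal
in $\bar\nf$. Now $\bar\nf$ is generated by the $\gf^{-\alpha}$ with $\alpha$
simple. Therefore every weight of $\bar\nf/\jf$ is the negative of a sum of roots
from
$$\Pi_\gamma:=\{\alpha\text{ simple}\mid\bar\alpha\in\Q\gamma\}.$$

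Choose $X\in\gf^{-\alpha}$ with $EX\neq0$. Then $X\notin\jf$. Either
$\gamma=\alpha$, or $\gamma=\alpha+\beta$ and there is $X'\in\gf^{-\beta}$ with
$\la EX,X'\ra\ne0$. In the second case $EX'\neq 0$, so that $X'\notin\jf$. In both
cases $\gamma$ is a sum of roots from $\Pi_\gamma$.

Write $\gamma=\sum_{\tau\in S}n_\tau\tau$ with $n_\tau\ge0$, and choose $\tau$ with
$n_\tau>0$. Every spherical root is a non-negative combination of simple roots, so
only roots from $\Pi_\gamma$ can occur in $\tau$. Since $\tau\in\af_Z$, projecting
to $\af_Z$ gives $\tau\in\Q\gamma$.
\end{proof}

\subsection{Cocycles for one spherical root}\label{one root}

It remains to prove Proposition \ref{acute}. Let $H$ be the connected subgroup with
Lie algebra $\hf$, and put $Z=G/H$. We use the notation of Proposition
\ref{facts}(3), and we set $\af_\sigma=\af_Z\cap\sigma^\perp$. The Lie algebra of
$A^\sigma$ is $\af_H\oplus\af_\sigma$. The map $Z\to\hat Z$ is a principal bundle
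for the split torus $HA^\sigma/H$, which has dimension $\dim\af_Z-1$. For a point
$y$ of $Z$ we write $\hf_y$ for its isotropy algebra, and $\hat y$ for its image in
$\hat Z$. The algebra $\hf_y$ depends only on $\hat y$.

We begin with the choice of $\xi$. If $\hat y$ is fixed by $A$, then $A$ acts on
the fiber over $\hat y$ through a homomorphism $A\to HA^\sigma/H$. Its kernel has
Lie algebra $\af\cap\hf_y$, and therefore
\begin{equation}\label{codim}
\dim(\af\cap\hf_y)>\dim\af_H\,.
\end{equation}
This homomorphism is locally constant on the fixed point set $\hat Z^A$. Hence the
spaces $\af_Z\cap\hf_y$, for $\hat y\in\hat Z^A$, form a finite set $\mathcal V$
of rational subspaces of $\af_Z$. We fix $\xi\in\af_Z\cap\af_\Q$ such that
\begin{equation}\label{generic}
\begin{gathered}
\la\gamma,\xi\ra=0,\qquad\la\sigma,\xi\ra\neq0,\\
\text{$\xi$ is not orthogonal to any $V\in\mathcal V$ with $V\not\subseteq k\gamma$.}
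\end{gathered}
\end{equation}
This excludes finitely many proper subspaces of $\af_Z\cap\gamma^\perp$, so it
suffices to prove the proposition for such $\xi$.

\begin{lemma}\label{point}
Let $\uf_\sigma$ be the sum of the root spaces for the positive multiples of
$\sigma$. There is a $k$-rational $u\in\exp\uf_\sigma$ such that the point $x=uz_0$
satisfies
$$\la\xi,\hf_x\ra=0\qquad\text{and}\qquad\gf^{-\gamma}\subseteq\hf_x\,.$$
\end{lemma}

\begin{proof}
Define $e\in\uf$ by $\la e,X\ra=-\la\xi,TX\ra$ for $X\in\bar\uf$. Then $\xi+e$ is
orthogonal to $\hf$. The weights of $T$ are positive multiples of $\sigma$, and so
$e\in\uf_\sigma$. By Lemma \ref{exp} we can write $\xi+e=\Ad(u^{-1})\xi$ with
$u\in\exp\uf_\sigma$. This gives the first assertion.

Since $u$ commutes with $A^\sigma$, this torus normalizes $\hf_x$. Consider its
weight spaces
$$\gf_\pm=\bigoplus_{\beta\in\gamma+\Q\sigma}\gf^{\pm\beta},\qquad
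\hf_\pm=\hf_x\cap\gf_\pm\,.$$
The algebra $\hf_x$ is complementary to $\df\oplus\uf$, and hence $\hf_\pm$ is
complementary to $\uf\cap\gf_\pm$ in $\gf_\pm$. A root $\beta\in\gamma+\Q\sigma$
lies in $\af_Z$ and is therefore not a root of $\lf$. So exactly one of $\pm\beta$
is a root of $\uf$. It follows that
\begin{equation}\label{half}
\dim\hf_++\dim\hf_-=\dim\gf_+\,.
\end{equation}
Now consider the pairing $\la\xi,[X,X']\ra$ on $\gf_-\times\gf_+$. By
(\ref{generic}), the only element of $\gamma+\Q\sigma$ orthogonal to $\xi$ is
$\gamma$. So the two kernels of the pairing are $\gf^{-\gamma}$ and $\gf^\gamma$.
The pairing vanishes on $\hf_-\times\hf_+$, and
$\hf_+\cap\gf^\gamma\subseteq\hf_x\cap\uf=0$. Hence
$$\dim\hf_--\dim(\hf_-\cap\gf^{-\gamma})+\dim\hf_+\le\dim\gf_+-\dim\gf^\gamma .$$
By (\ref{half}) this means that $\gf^{-\gamma}\subseteq\hf_-$.
\end{proof}

Next we attach an invariant to the cocycle $C$. Let $y=gz_0\in Z(K)$, and let
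$\eta\in\hf_y^\perp$ and $X\in\hf_y$ satisfy $[\eta,X]=0$. Put
$$\varphi(y,\eta,X):=\la\eta,\Ad(g)\,C\Ad(g)^{-1}X\ra\,.$$
A coboundary contributes nothing to this number, since
$\la\eta,[X,W]\ra=\la[\eta,X],W\ra=0$ for all $W\in\gf$. Moreover, the connected
group $H$ acts trivially on $H^1(\hf,\gf/\hf)$. Hence $\varphi$ does not depend on
the choice of $g$, and it is invariant under $G(K)$.

Fix $X\in\gf^{-\gamma}$. By Lemma \ref{point} the number $\varphi(x,\xi,X)$ is
defined. Conjugation by $u$ changes $C$ only in weights $\gamma+j\sigma$ with
$j>0$, and so
$$\varphi(x,\xi,X)=\la\xi,C_\gamma X\ra\,.$$
We have to show that this is zero.

Let $\lambda$ be a cocharacter of $A$ which is a positive multiple of $\gamma$.
Then $\la\sigma,\lambda\ra>0$. By Proposition \ref{facts}(3) the limit
$\hat x_\infty=\limit\lambda\hat x$ exists in $\hat Z\cup D$. As $\hat x$ is fixed
by $A^\sigma$, the limit is fixed by $A$. The corresponding subalgebra
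$$\hf_\infty=\limit\lambda\hf_x$$
is $A$-stable, contains $\af_H$ and is orthogonal to $\xi$. There are two cases.

\medskip
{\it Case 1: $\hat x_\infty\in\hat Z$.}
The space $\af_Z\cap\hf_\infty$ belongs to $\mathcal V$. It is non-zero by
(\ref{codim}) and orthogonal to $\xi$, so by (\ref{generic}) it equals $k\gamma$.
Thus $\lambda$ acts trivially on the fiber of $Z\to\hat Z$ over $\hat x_\infty$.
Pull this torus bundle back along the curve $s\mapsto\lambda(s)\hat x$,
$s\in\Gm\cup\{\infty\}$. An equivariant line bundle on the affine line is
determined by its weight at the fixed point, so the pullback is equivariantly
trivial. Therefore $\limit\lambda x$ exists in $Z$.

We can now write $\lambda(s)x=g(s)z_0$ with $g(s)\in G(K[[s^{-1}]])$. This shows
that $\varphi(\lambda(s)x,\xi,X)$ is regular at $s=\infty$. On the other hand,
invariance gives
$$\varphi(x,\xi,X)=\varphi\big(\lambda(s)x,\xi,\Ad(\lambda(s))X\big)
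=s^{-\la\gamma,\lambda\ra}\,\varphi(\lambda(s)x,\xi,X)\,.$$
Since $\la\gamma,\lambda\ra>0$, we conclude that $\varphi(x,\xi,X)=0$.

\medskip
{\it Case 2: $\hat x_\infty\in D$.}
Then $\hf_\infty=\Ad(g)\hf_\emptyset$ for some $g\in G(K)$. The normalizer of the
unipotent radical of $\hf_\infty$ is the parabolic subgroup $g\bar Qg^{-1}$. It is
defined over $k$ and contains $A$. By \cite{BT} it is therefore conjugate to
$\bar Q$ under an element $n\in N_G(A)(k)$. Then $ng\in\bar Q(K)$, and hence
$$\Ad(n)\hf_\infty=\lf_1\oplus\bar\uf\,,$$
where $\lf_1$ is conjugate to $\lf_H$ under $L(K)$. In particular
$\lf_1\supseteq\lf_{\mathrm n}$ and $\af\cap\lf_1=\af_H$. Let $w$ be the action of
$n$ on $\af$. As $\af_H\subseteq\hf_\infty$, it follows that $w$ preserves $\af_H$,
and hence also $\af_Z$.

We have $\limit{w\lambda}\hf_{nx}=\lf_1\oplus\bar\uf$, and this algebra spans $\gf$
together with $\pf$. That property is open and $A$-invariant, so $\hf_{nx}$ has it
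too. Thus $nx$ lies in the open $P$-orbit:
\begin{equation}\label{back}
nx=pz_0\qquad\text{with }p\in P(K).
\end{equation}

\begin{lemma}\label{reflection}
The restriction of $w$ to $\af_Z$ is $s_\sigma$.
\end{lemma}

\begin{proof}
The torus $A^\sigma$ acts on $Z$ from the right, commuting with $G$. Let
$Y\in\af_\sigma$. At $x=uz_0$ its right action agrees with its left action, since
$u$ centralizes $Y$. At the point (\ref{back}) the right action of $Y$ therefore
agrees with the left action of $wY$, and also with that of $\Ad(p)Y$. Hence
$$\Ad(p^{-1})wY-Y\in\hf\cap\pf\subseteq\lf_H\,.$$
Pairing with an element of $\af_Z$ defines a character of $\pf$ which vanishes on
$\hf\cap\pf$. It follows that $wY-Y$ is orthogonal to $\af_Z$, and so $wY=Y$. As
$w$ is orthogonal, its restriction to $\af_Z$ is $s_\sigma$ or the identity.

Suppose it is the identity. Then $n$ normalizes $A^\sigma$, so that $\hf_{nx}$ is
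$A^\sigma$-stable, and $\limit\lambda\hf_{nx}=\lf_1\oplus\bar\uf$. Let $\df_1$ be
the orthogonal complement of $\lf_1$ in $\lf$. Then $\hf_{nx}$ is the graph of a
map $R:\lf_1\oplus\bar\uf\to\df_1\oplus\uf$ with $\limit\lambda R=0$. The weights
of $R$ are multiples of $\sigma$, and they are negative multiples because
$\la\sigma,\lambda\ra>0$. But every weight of
$\Hom(\lf_1\oplus\bar\uf,\df_1\oplus\uf)$ is non-negative on $\xi_0$, while
$\la\sigma,\xi_0\ra>0$. So $R=0$.

It follows that $\hf_{nx}$ is $A$-stable, and then so is $\hf_x$. Hence
$\Ad(u)\hf=\hf_x=\limit{-\lambda}\hf_x=\hf_\emptyset$. Both $\hf$ and
$\hf_\emptyset$ are normalized, so Lemma \ref{norm} gives $u=1$ and $T=0$. This
contradicts $S=\{\sigma\}$.
\end{proof}

We can now finish Case 2. By invariance and (\ref{back}),
$$\varphi(x,\xi,X)=\varphi(nx,w\xi,\Ad(n)X)
=\la w\xi,\Ad(p)\,C\Ad(p)^{-1}\Ad(n)X\ra\,.$$
Here $w\xi$ has weight zero, and $\Ad(n)X$ has weight $-s_\sigma\gamma$ by Lemma
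\ref{reflection}. So only the component of weight $s_\sigma\gamma$ of
$\Ad(p)\,C\Ad(p)^{-1}$ contributes. Every weight $\mu$ of this operator satisfies
$\la\mu,\xi_0\ra\ge\la\gamma,\xi_0\ra$, since this holds for $C$ and conjugation by
$p$ only adds positive roots. However, $\la\gamma,\sigma\ra>0$ implies
$$\la s_\sigma\gamma,\xi_0\ra<\la\gamma,\xi_0\ra\,.$$
Hence $\varphi(x,\xi,X)=0$. This completes the proof of Proposition \ref{acute},
and with it that of Theorem \ref{main}. \qed

\section{Isomorphisms of spherical spaces}

Isomorphic spherical spaces have the same parabolic subgroup $Q$ and the same set
$S$. Given these, the isomorphisms are described as follows.

\begin{theorem}[Isomorphism theorem, general case]\label{iso}
Let $Z=G/H$ and $Z'=G/H'$ be spherical spaces with the same $Q$ and $S$.
Restriction to the slice is a bijection from the set of $G$-isomorphisms $Z\to Z'$
onto the set of those $L$-isomorphisms $Z_\el\to Z'_\el$ which extend to a
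$G$-isomorphism $Z_\sigma\to Z'_\sigma$ for every $\sigma\in S$. This holds for
isomorphisms over $k$ as well as over $K$.
\end{theorem}

\begin{proof}
The slice is intrinsic, so a $G$-isomorphism maps $Z_\el$ onto $Z'_\el$, and it is
determined by this restriction. Let $f:Z_\el\to Z'_\el$ be an $L$-isomorphism over
$K$. Since $\lf_{\mathrm n}\subseteq\hf'$, we can write $f(z_0)=l\,z_0'$ with
$l\in(MA)(K)$. Then
\begin{equation}\label{same L}
L\cap H=L\cap lH'l^{-1}.
\end{equation}
The algebra $\Ad(l)\hf'$ is normalized and has the form $\lf_H\oplus\Gr(T'')$,
where $T''$ is the conjugate of $T'$ by $l$. As $l$ commutes with $A$, the maps
$T''$ and $T'$ have the same weights, and
$\lf_H\oplus\Gr((T'')^\sigma)=\Ad(l)\hf'_\sigma$.

The map $f$ extends to $Z$ if and only if $H=lH'l^{-1}$. By (\ref{same L}) and the
last assertion of Lemma \ref{norm}, this is equivalent to $\hf=\Ad(l)\hf'$. In the
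same way, $f$ extends to $Z_\sigma$ if and only if $\hf_\sigma=\Ad(l)\hf'_\sigma$.
The assertion over $K$ now follows from Theorem \ref{main}. Extensions are unique,
so they are defined over $k$ whenever $f$ is.
\end{proof}

\begin{cor}
As subgroups of $\Aut_L(Z_\el)$,
$$\Aut_G(Z)=\bigcap_{\sigma\in S}\Aut_G(Z_\sigma)\,.$$
\end{cor}

The torus $A$ rescales the maps $T^\sigma$ independently of each other. Over $\R$
and over $K$ we can therefore test the degenerations one at a time.

\begin{cor}\label{conj}
Let $k=\R$ and let $A_0$ be the identity component of $A(\R)$, or let $k=K$ and
$A_0=A(K)$. Two normalized spherical subalgebras $\hf$ and $\hf'$ are conjugate
under $A_0N(k)$ if and only if $\hf_\emptyset=\hf'_\emptyset$, $S=S'$, and
$\hf_\sigma$ is conjugate to $\hf'_\sigma$ under $A_0N(k)$ for each $\sigma\in S$.
\end{cor}

\begin{proof}
The group $N\cap L$ is contained in $H$, and $A$ preserves the normalization. By
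Lemma \ref{norm}, normalized spherical subalgebras are thus conjugate under
$A_0N(k)$ if and only if they are conjugate under $A_0$. So the condition is
necessary. Conversely, let $\hf'_\sigma=\Ad(a_\sigma)\hf_\sigma$ with
$a_\sigma\in A_0$. As $S$ is linearly independent, there is $a\in A_0$ with
$\sigma(a)=\sigma(a_\sigma)$ for all $\sigma\in S$. The weights of $T^\sigma$ are
integer multiples of $\sigma$, and so $\Ad(a)\hf$ and $\hf'$ have the same
degenerations. They are equal by Theorem \ref{main}.
\end{proof}

\begin{cor}
Let $k$ be algebraically closed. Two spherical spaces $Z$ and $Z'$ are isomorphic
if and only if they have the same $Q$, $L\cap H$ and $S$, and
$Z_\sigma\simeq Z'_\sigma$ for all $\sigma\in S$.
\end{cor}

\begin{proof}
Here $P=AN$ is a Borel subgroup and $L\cap H$ contains $[L,L]$, so that $L\cap H$
is normal in $L$. The condition is thus necessary. Conversely, an isomorphism
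$Z_\sigma\simeq Z'_\sigma$ preserves the slice, and hence $\hf_\sigma$ and
$\hf'_\sigma$ are conjugate under $A$. By Corollary \ref{conj} and its proof,
$\hf'=\Ad(a)\hf$ for some $a\in A$. Now $H'=aHa^{-1}$ by Lemma \ref{norm}.
\end{proof}

The data $Q$, $L\cap H$, $S$, and Luna's invariants of each $Z_\sigma$, can be read
off from Luna's invariants of $Z$. For spaces with one spherical root it is
classical that these invariants determine the space (see \cite{Ak}, \cite{Lu}).
The last corollary therefore yields the uniqueness theorem of \cite{Lo}.

\begin{rmk}\label{family}
Over $\R$ the spaces $Z_\sigma$ cannot be replaced by discrete data. The following
subgroups appear in \cite{BB}. Let $G=\mathrm{SU}(n,1)$ with $n\ge3$, so that
$\bar\nf=\C^{n-1}\oplus\R$ and $M$ acts on $\C^{n-1}$ through $\mathrm U(n-1)$. For
a real plane $V\subset\C^{n-1}$ let $M_V$ be its stabilizer in $M$, and put
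$$H_V=M_VA\exp(V^\perp\oplus\R)\,.$$
The group $M_VA$ is transitive on $V\setminus\{0\}$, and so $H_V$ has an open orbit
on $G/P$. The K\"ahler angle of $V$ is an invariant of the conjugacy class of
$H_V$, and it takes all values in $[0,\pi/2]$. Theorem \ref{iso} shows that, once
the slice is given, all moduli of real spherical spaces come from spaces with a
single spherical root, as in this example, and from the way these are identified
along the slice.
\end{rmk}

\end{document}
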